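\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin=2.7cm,hmargin=2.3cm]{geometry}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\p{\mathbb P}
\newcommand\F{\mathcal F}
\newcommand\TT{\mathcal T}
\newcommand\CC{\mathcal C}
\newcommand\RR{\mathcal R}
\newcommand\V{\mathcal V}
\newcommand\tr{\mathfrak t}
\newcommand\dd{\,{\rm d}}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Assumption}{Assumption}

\begin{document}

\title[Linear conservative noise]{Global regularity for the Euler and SQG equations under linear conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

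\begin{abstract}
We study non-local transport equations on $\T^d$ driven by a linear Stratonovich noise that preserves every Sobolev norm. Suppose that the noise turns the phase of each Fourier mode independently, with amplitude $\nu|k|^\alpha$. For incompressible equations and $\alpha\ge(d+2)/4$, we prove that the solution issued from any smooth datum is global with probability $1$, however small $\nu>0$ is. This covers the inviscid SQG equation with noise of order one and the 3D Euler equations with noise of order $5/4$. For a local noise of order three, driven by finitely many Brownian motions, we also obtain pathwise uniqueness and energy conservation for all weak solutions of bounded energy. Finally, both noises make the solution map locally Lipschitz in $H^s$. This last result includes the C\'ordoba--C\'ordoba--Fontelos equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

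The subject of this paper is the family of non-local transport equations
\begin{equation}\label{det}
u_t+B(u,u)=0,\qquad B(f,g)=\Pi\big[(\TT f\cdot\nabla)g\big],\qquad x\in\T^d,
\end{equation}
where $\TT$ and $\Pi$ are Fourier multipliers of order zero. It contains the C\'ordoba--C\'ordoba--Fontelos (CCF) equation, the surface quasi-geostrophic (SQG) equation, the incompressible porous media (IPM) equation and the Euler equations. Smooth solutions of the CCF equation blow up in finite time \cite{CCF,SV}. Alp\"oge, Buckmaster and Coiculescu \cite{ABC} have recently constructed blow-up from smooth data for the Euler equations on $\T^3$. As far as we know, the question is open for SQG.

Taking the CCF equation as a model for SQG and Euler, Alonso-Or\'an, Miao and Tang \cite{AMT} asked which noises prevent blow-up, how likely blow-up is otherwise, and whether noise changes the dependence on initial data. We take up these questions for the whole family \eqref{det}, with the linear noise
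\begin{equation}\label{spde}
{\rm d}u+B(u,u)\dd t=\sum_j L_ju\circ{\rm d}W_j,\qquad u(0)=u_0 .
\end{equation}
Here the $W_j$ are independent Brownian motions and the $L_j$ are skew-adjoint scalar Fourier multipliers. Such a noise does not change the modulus of any Fourier coefficient, so it neither damps nor smooths.

\subsection{Noise and blow-up}

The results known to us for fluid models are of three kinds.

Superlinear noise can prevent blow-up with probability $1$. This is proved for CCF in \cite{AMT}, in an abstract setting in \cite{RTW}, and for Euler in \cite{BMX}. The intensity of the noise is then a growing function of a norm of the solution.

Linear It\^o noise acts as a damping. It gives global solutions with high probability when the intensity is large compared with the datum \cite{GV,BNSW}. It does not conserve energy, and for CCF it leaves a positive probability of blow-up \cite{AMT}.

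Transport noise is linear and conservative. For viscous equations, a suitable transport noise of large intensity gives global solutions with high probability \cite{FL,Ag}. Jiao and Romito \cite{JR} delay blow-up in three-dimensional fluids with a pseudo-transport noise. For CCF, blow-up persists under transport noise \cite{AGMT}.

This leaves the following question.
\begin{itemize}
\item[\textbf{(Q-1)}] Can a linear, energy-conserving noise, chosen independently of the datum, make the inviscid Euler or SQG equations globally regular with probability $1$?
\end{itemize}
Theorems \ref{T:phase} and \ref{T:local} show that it can. The closest precedents are for one-dimensional dispersive equations, where white-noise dispersion gives global well-posedness for the quintic Schr\"odinger equation \cite{DT} and for KdV \cite{CG}. Noise acting only on the phases of the Fourier modes has been used in wave turbulence \cite{Fa,ST}.

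\subsection{Noise and dependence on initial data}

The deterministic solution maps of Euler and SQG are not uniformly continuous on bounded subsets of $H^s$ \cite{HM,In}. For CCF with a class of multiplicative noises, the answer in \cite{AMT} is also negative: uniform continuity and strong stability of exit times cannot both hold. We therefore ask:
\begin{itemize}
\item[\textbf{(Q-2)}] Can a noise without any smoothing effect improve the continuity of the solution map?
\end{itemize}
Theorem \ref{T:lip} shows that the solution map can become locally Lipschitz.

\subsection{Notation, definitions and hypotheses}

The torus $\T^d=(\R/2\pi\Z)^d$ carries its normalized measure. For $f$ of mean zero, with Fourier coefficients $\hat f_k$, we put
\[
\Lambda=(-\Delta)^{1/2},\qquad \|f\|_\sigma^2=\sum_{k\ne0}|k|^{2\sigma}|\hat f_k|^2,\qquad \|f\|_X=\|f\|_{L^\infty}+\|\TT f\|_{L^\infty}.
\]
We write $H^\sigma$ for the space of real $f$ with $\Pi f=f$ and $\|f\|_\sigma<\infty$, and $\langle\cdot,\cdot\rangle_\sigma$ for its inner product. The projection onto $|k|\le n$ is $P_n$. A \emph{triad} is a triple $(k,l,m)$ of nonzero vectors of $\Z^d$ with $k+l+m=0$. We always denote its largest length by $N$ and its smallest by $\ell$. The middle length is at least $N/2$.

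The stochastic basis $(\Omega,\F,\{\F_t\},\p)$ satisfies the usual conditions, initial data are $\F_0$-measurable, and $\inf\emptyset=\infty$.

\begin{Assumption}\label{A1}
The multipliers $\TT$ and $\Pi$ preserve real functions. Their matrix symbols vanish at $k=0$, and are smooth and homogeneous of degree zero on $\R^d\setminus\{0\}$. The operator $\Pi$ is an orthogonal projection.
\end{Assumption}

\begin{Assumption}\label{A2}
We have $d\ge2$, and $\operatorname{div}\TT f=0$ for all $f$.
\end{Assumption}

\textbf{Example.} Let $\mathbf P$ be the Leray projection on mean-zero fields. The Euler equations correspond to $\TT=\Pi=\mathbf P$. For scalar equations, $\Pi$ subtracts the mean. Then SQG is $\TT=\nabla^\perp\Lambda^{-1}$ and IPM is $\TT f=-\mathbf P(fe_2)$. These three equations satisfy both assumptions. The CCF equation, where $d=1$ and $\TT$ is the Hilbert transform, satisfies Assumption \ref{A1} only. Its mean does not enter the velocity and can be discarded.

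\begin{Assumption}\label{A3}
The symbol of $L_j$ is $i\varphi_j(k)$, where $\varphi_j$ is real and odd, and $a_k:=\frac12\sum_j\varphi_j(k)^2<\infty$. There is $\kappa>0$ such that every triad satisfies
\[
\lambda_{klm}:=\frac12\sum_j\big(\varphi_j(k)+\varphi_j(l)+\varphi_j(m)\big)^2\ge\kappa N^2 .
\]
\end{Assumption}

With $\Theta_k=\sum_j\varphi_j(k)W_j$, the It\^o form of \eqref{spde} is
\begin{equation}\label{ito}
{\rm d}\hat u_k=-\widehat{B(u,u)}_k\dd t-a_k\hat u_k\dd t+i\hat u_k\dd\Theta_k,\qquad k\neq0 .
\end{equation}

\textbf{Example (random phases).} Let $j$ run over a set containing one vector from each pair $\pm k\ne0$. For $\nu>0$ and $\alpha\ge1$, put
\begin{equation}\label{RP}
\varphi_j(k)=\nu|k|^\alpha\big(\mathbf 1_{k=j}-\mathbf 1_{k=-j}\big),\qquad\text{so that}\quad a_k=\tfrac{\nu^2}2|k|^{2\alpha}.
\end{equation}
No two vectors of a triad are opposite. Hence $\lambda_{klm}\ge a_k+a_l+a_m$, with equality when $k,l,m$ are distinct. Assumption \ref{A3} holds with $\kappa=\nu^2/2$.

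\textbf{Example (a local noise).} For $\nu>0$, take as right-hand side of \eqref{spde}
\begin{equation}\label{D3}
\nu\sum_{|\beta|=3}\partial^\beta u\circ{\rm d}W_\beta .
\end{equation}
For a triad and a unit vector $e$,
\[
\sum_{|\beta|=3}\frac{3!}{\beta!}\,e^\beta(k^\beta+l^\beta+m^\beta)=(e\cdot k)^3+(e\cdot l)^3+(e\cdot m)^3=3(e\cdot k)(e\cdot l)(e\cdot m).
\]
By compactness, the maximum of the last expression over $e$ is at least $c|k||l||m|$. Therefore
\begin{equation}\label{nonres}
\lambda_{klm}\gtrsim\nu^2N^4\ell^2,
\end{equation}
and Assumption \ref{A3} holds again.

\begin{Definition}[Pathwise solutions]
Let $s>d/2+1$. A maximal solution in $H^s$ is a pair $(u,\tau^*)$ with the following properties. The stopping time $\tau^*$ is positive. The process $u\in C([0,\tau^*);H^s)$ is adapted and satisfies \eqref{ito} and $u(0)=u_0$. On $\{\tau^*<\infty\}$ we have $\|u(t)\|_s\to\infty$ as $t\uparrow\tau^*$.
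\end{Definition}

Under Assumption \ref{A2}, $B(f,g)=\Pi\operatorname{div}(\TT f\otimes g)$ makes sense for $f,g\in H^0$.

\begin{Definition}[Weak solutions]
Under Assumption \ref{A2}, a weak solution is an adapted $H^0$-valued process on $[0,\infty)$ whose Fourier coefficients are continuous and satisfy \eqref{ito}, and such that $\sup_{t\le T}\|u(t)\|_0<\infty$ almost surely for every $T$.
\end{Definition}

\subsection{Main results and remarks}

We begin with the local theory and a bound on the probability of blow-up.

\begin{Theorem}\label{T:loc}
Let Assumptions \ref{A1} and \ref{A3} hold, let $s>d/2+1$ and $u_0\in H^s$. Then \eqref{spde} has a unique maximal solution $(u,\tau^*)$ in $H^s$. There is a constant $C$, independent of the noise, with the following properties.
\begin{enumerate}
\item If $\|u_0\|_s\le R$, then $\|u(t)\|_s\le2R$ for $t\le 1/(CR)$.
\item If $\kappa\ge C$, then $\p\{\tau^*\le T\}\le C(1+T)\kappa^{-1}\E\|u_0\|_s^2$ for all $T>0$.
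\end{enumerate}
If Assumption \ref{A2} also holds, then $\|u(t)\|_0=\|u_0\|_0$ on $[0,\tau^*)$.
\end{Theorem}

Our main result answers (Q-1).

\begin{Theorem}[Random phases prevent blow-up]\label{T:phase}
Let Assumptions \ref{A1} and \ref{A2} hold. Let the noise be given by \eqref{RP}, with
\[
\nu>0,\qquad \alpha\ge\frac{d+2}4 .
\]
Then for every $s>d/2+1$ and every $u_0\in H^s$,
\[
\p\{\tau^*=\infty\}=1 .
\]
In particular, smooth data give global smooth solutions almost surely. This applies to SQG and IPM with $\alpha=1$, and to the 3D Euler equations with $\alpha=5/4$.
\end{Theorem}

\begin{Remark}
For $\alpha=1$, compare \eqref{RP} with the transport noise $\nu\sum_j\partial_ju\circ{\rm d}W_j$. Each phase $\Theta_k$ has the same law in the two cases, and both It\^o corrections equal $\frac{\nu^2}2\Delta u$. The transport noise only translates the solution. The regularization is therefore due to the independence of the phases.
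\end{Remark}

\begin{Remark}
The proof of Theorem \ref{T:phase} has two parts.
\begin{itemize}
\item We add a cubic corrector to $\|u\|_s^2$. This is the perturbed test function method \cite{PSV}, a stochastic counterpart of normal forms \cite{Sh}. It shows that the inviscid equation obeys a regularity criterion of Prodi--Serrin type. If only the energy were available, this criterion would require $\alpha\ge1+d/2$.
\item We verify the criterion by writing $u=v+Z$, where $Z$ is a stochastic convolution. Independence of the phases spreads $Z$ evenly in space, so the energy controls all its $L^q$ norms. The remainder $v$ solves a dissipative equation and has finite dissipation. The threshold $(d+2)/4$ is then Lions' exponent for hyperviscosity \cite{Li}.
\end{itemize}
Subtracting a stochastic convolution is classical \cite{BT}. The use of the semigroup of the It\^o correction in a conservative equation comes from \cite{FGL}, where the convolution is made small by a scaling limit. Here there is no small parameter. For $d=2$ and $\alpha=1$ we also use the argument of Brezis and Gallouet \cite{BG}.
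\end{Remark}

At the price of a higher order, the noise can be taken local and finite-dimensional. It then also restores uniqueness in the energy class.

\begin{Theorem}[A local noise]\label{T:local}
Let $d\in\{2,3\}$, let Assumptions \ref{A1} and \ref{A2} hold, and let the noise be \eqref{D3} with $\nu>0$.
\begin{enumerate}
\item If $s>d/2+1$ and $u_0\in H^s$, then $\tau^*=\infty$ almost surely. If $\|u_0\|_0\le R$, then
\[
\E\|u(t)\|_s^2\le3e^{Ct}\,\E\|u_0\|_s^2,\qquad C=C(s,\nu,R).
\]
\item Every $u_0\in H^0$ has exactly one weak solution, up to indistinguishability. This solution belongs to $C([0,\infty);H^0)$ and conserves energy.
\end{enumerate}
\end{Theorem}

Theorem \ref{T:local} is a multi-dimensional counterpart of the results on KdV in \cite{CG}. With transport noise, by contrast, weak solutions of the 3D Euler equations are not unique \cite{HLP}.

The last result answers (Q-2). It does not need incompressibility, so it applies to CCF.

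\begin{Theorem}[Lipschitz dependence]\label{T:lip}
Let Assumptions \ref{A1} and \ref{A3} hold, and let $s>d/2+1$ and $R,T>0$. Let $u,u'$ be maximal solutions with $\|u_0\|_s,\|u_0'\|_s\le R$. Let $\tau$ be the first time at which $\|u\|_s$ or $\|u'\|_s$ reaches $2R$. Then
\[
\E\sup_{t\le T\wedge\tau}\|u(t)-u'(t)\|_s\le C(s,\kappa,R,T)\,\E\|u_0-u_0'\|_s .
\]
In particular, for some $T=T(R)>0$, the solution map is Lipschitz from the ball of radius $R$ in $L^\infty(\Omega;H^s)$ to $L^1(\Omega;C([0,T];H^s))$.
\end{Theorem}

\begin{Remark}
We point out the limits of these results. The noises are not of transport type, and the proofs use the periodic setting. For CCF, which does not conserve the $L^2$ norm, we obtain Theorems \ref{T:loc} and \ref{T:lip} but not global existence. The same is true for $d=3$ and $1\le\alpha<5/4$. At $\alpha=1$, the equation for $v$ would be a forced three-dimensional Navier--Stokes system.
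\end{Remark}

\subsection*{Plan of the paper}
Section \ref{S2} collects standard estimates. Section \ref{S3} constructs the corrected energy and proves Theorem \ref{T:loc}. Theorems \ref{T:phase}, \ref{T:local} and \ref{T:lip} are proved in Sections \ref{S4}, \ref{S5} and \ref{S6}.

\section{Preliminaries}\label{S2}

We use the fractional Leibniz rule \cite{KP,BOZ}. For $f,g$ of mean zero, $\sigma>0$, $2<p\le\infty$ and $1/r=1/2+1/p$, it states that
\begin{equation}\label{leib}
\|\Lambda^\sigma(fg)\|_{L^r}\lesssim\|f\|_{L^p}\|g\|_\sigma+\|f\|_\sigma\|g\|_{L^p}.
\end{equation}
For $s>d/2+1$, the commutator estimate of \cite{KP}, integration by parts and the algebra property of $H^{s-1}$ give
\begin{equation}\label{kato}
\begin{gathered}
|\langle B(f,g),g\rangle_\sigma|\lesssim\|f\|_s\|g\|_\sigma^2\quad(\sigma=0,s),\\
\|B(f,g)\|_0\lesssim\|f\|_0\|g\|_s,\qquad \|B(f,g)\|_{s-1}\lesssim\|f\|_s\|g\|_s .
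\end{gathered}
\end{equation}

\begin{Lemma}\label{L:conv}
Let $s>d/2+1$. Summing over all triads, we have
\[
\sum N^{2s}|\hat f_k||\hat g_l||\hat h_m|\lesssim\|f\|_s\|g\|_s\|h\|_s,\qquad
\sum N^{2s-1}|\hat f_k||\hat g_l||\hat h_m|\lesssim\|f\|_{s-1}\|g\|_s\|h\|_s .
\]
\end{Lemma}

\begin{proof}
Distribute the power of $N$ between the two largest frequencies and apply the Cauchy--Schwarz inequality to them. For the smallest frequency, use $\sum_k|\hat f_k|\lesssim\|f\|_{s-1}$.
\end{proof}

\begin{Lemma}\label{L:heat}
Let $S_\rho=\exp(-\frac{\nu^2}2\rho\Lambda^{2\alpha})$. For $\beta>0$ and $\sigma\in\R$,
\begin{equation}\label{square}
\int_0^\infty\rho^{\beta/\alpha-1}\|S_\rho f\|_{\sigma+\beta}^2\dd\rho=c\,\|f\|_\sigma^2,\qquad c=c(\alpha,\beta,\nu).
\end{equation}
Let $\mathfrak m$ be smooth and homogeneous of degree $j\ge0$ on $\R^d\setminus\{0\}$, with $\mathfrak m(0)=0$. If $1\le r\le\infty$ and $j+d/r>0$, then
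\begin{equation}\label{smooth}
\|\mathfrak m(D)S_\rho f\|_{L^\infty}\lesssim\rho^{-\frac{j+d/r}{2\alpha}}\|f\|_{L^r}.
\end{equation}
\end{Lemma}

\begin{proof}
Identity \eqref{square} is checked mode by mode. The part of the kernel of $\mathfrak m(D)S_\rho$ at frequencies $|k|\sim2^n$ has $L^1$ norm $O(2^{nj}e^{-c\rho2^{2\alpha n}})$. Bernstein's inequality and summation over $n$ give \eqref{smooth}.
\end{proof}

\begin{Lemma}\label{L:super}
Let $Y\ge0$ be continuous. Suppose that ${\rm d}Y=D\dd t+{\rm d}M$ up to a stopping time $\tau$, where $M$ is a local martingale and $D\le cY$ with $c\ge0$. Then $\E[Y_{T\wedge\tau}|\F_0]\le e^{cT}Y_0$, and
\[
\p\Big\{\sup_{t\le T\wedge\tau}Y_t\ge y\,\Big|\,\F_0\Big\}\le\frac{e^{cT}Y_0}{y},\qquad
\E\Big[\sup_{t\le T\wedge\tau}Y_t^{1/2}\,\Big|\,\F_0\Big]\le2e^{cT/2}Y_0^{1/2}.
\]
\end{Lemma}

\begin{proof}
The process $e^{-c(t\wedge\tau)}Y_{t\wedge\tau}$ is a non-negative local supermartingale. This gives the first two bounds. The third follows by integrating the second.
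\end{proof}

\section{Proof of Theorem \ref{T:loc}}\label{S3}

\subsection{Local existence and uniqueness}

Let $U_t$ be the multiplier with symbol $e^{i\Theta_k(t)}$. For almost every $\omega$, this is a strongly continuous family of isometries of each $H^\sigma$, and it commutes with $P_n$. By It\^o's formula, \eqref{ito} is equivalent to
\begin{equation}\label{path}
\partial_t\tilde u=-U_t^{-1}B(U_t\tilde u,U_t\tilde u),\qquad\tilde u=U_t^{-1}u .
\end{equation}
The right-hand side obeys \eqref{kato} with the same constants as $B$. The usual energy method therefore applies for each $\omega$, as we now recall.

The Galerkin approximations of \eqref{path} satisfy $\frac{\rm d}{{\rm d}t}\|\tilde u\|_s\le C_1\|\tilde u\|_s^2$. They are thus bounded by $\|u_0\|_s/(1-C_1t\|u_0\|_s)$. The $H^0$ estimates in \eqref{kato} show that they form a Cauchy sequence in $C_tH^0$, since the truncation error is $O(n^{1-s})$. The same estimates give uniqueness among solutions bounded in $H^s$.

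The limit is weakly continuous in $H^s$ and satisfies the same bound, so it is strongly continuous at $t=0$. Restarting \eqref{path} at any time, forwards and backwards, gives continuity in $H^s$. Iteration produces the maximal solution and proves (1). The solution on $[0,t]$ is a measurable function of $u_0$ and of the phases on $[0,t]$, so it is adapted. Under Assumption \ref{A2} we have $\langle B(u,u),u\rangle_0=0$, and the energy is conserved.

\subsection{The corrected energy}

For a triad, put
\[
\tr_{klm}(f,g,h)=i|m|^{2s}\big(\widehat{\TT f}_k\cdot l\big)\big(\hat g_l\cdot\hat h_m\big).
\]
Then $\langle B(f,g),P_nh\rangle_s=\sum_{|m|\le n}\tr_{klm}(f,g,h)$ for $h=\Pi h$, and
\[
|\tr_{klm}(f,g,h)|\lesssim N^{2s+1}|\hat f_k||\hat g_l||\hat h_m| .
\]
For $0<\delta\le\infty$, define the real trilinear forms
\[
\CC=\sum\frac{1-e^{-\delta\lambda_{klm}}}{\lambda_{klm}}\,\tr_{klm},\qquad
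\RR=\sum e^{-\delta\lambda_{klm}}\,\tr_{klm}.
\]
We will use the elementary bounds
\begin{equation}\label{elem}
\frac{1-e^{-\delta\lambda}}\lambda\le\min\big\{\lambda^{-1},(\delta/\lambda)^{1/2}\big\},\qquad e^{-\delta\lambda}\le(\delta\lambda)^{-1/2}.
\end{equation}
By Assumption \ref{A3} and Lemma \ref{L:conv}, the sums converge absolutely, and
\begin{gather}
|\CC(f,g,h)|\lesssim(\delta/\kappa)^{1/2}\|f\|_s\|g\|_s\|h\|_s,\qquad
|\RR(f,g,h)|\lesssim(\delta\kappa)^{-1/2}\|f\|_s\|g\|_s\|h\|_s,\label{C1}\\
|\CC(f,g,h)|\lesssim\kappa^{-1}\|f\|_{s-1}\|g\|_s\|h\|_s .\label{C2}
\end{gather}
In \eqref{C2}, the $H^{s-1}$ norm may be placed on any one of the three arguments.

\begin{Lemma}\label{L:corr}
Let $u,u'$ be maximal solutions in $H^s$. Put $w=u-u'$, $F=B(u,u)$, $F'=B(u',u')$ and $G=F-F'=B(u,w)+B(w,u')$. Define
\begin{align*}
E&=\|w\|_s^2-2\CC(u,w,w)-2\CC(w,u',w),\\
\tfrac12D&=\CC(F,w,w)+\CC(u,G,w)+\CC(u,w,G)-\RR(u,w,w)\\
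&\quad+\CC(G,u',w)+\CC(w,F',w)+\CC(w,u',G)-\RR(w,u',w).
\end{align*}
Then $M_t=E(t)-E(0)-\int_0^tD\dd t'$ is a continuous local martingale as long as both solutions exist.
\end{Lemma}

\begin{proof}
Stop the processes when $\|u\|_s+\|u'\|_s$ reaches a given level. The noise does not change $|\hat w_m|$, so
\begin{equation}\label{trunc}
\frac{\rm d}{{\rm d}t}\|P_nw\|_s^2=-2\sum_{|m|\le n}\big[\tr_{klm}(u,w,w)+\tr_{klm}(w,u',w)\big].
\end{equation}
Fix a triad, and write $\lambda=\lambda_{klm}$ and $\tr=\tr_{klm}(u,w,w)$. It\^o's formula gives
\[
{\rm d}\tr=-\lambda\tr\dd t-\big[\tr_{klm}(F,w,w)+\tr_{klm}(u,G,w)+\tr_{klm}(u,w,G)\big]\dd t+i\tr\dd(\Theta_k+\Theta_l+\Theta_m).
\]
A similar formula holds for $\tr_{klm}(w,u',w)$. Multiply both by $-2(1-e^{-\delta\lambda})/\lambda$ and sum over the triads with $|m|\le n$ and $N\le n'$.

The drift and the increment in the resulting identity are bounded uniformly in $n'$, and they converge as $n'\to\infty$. This follows from \eqref{C2}, \eqref{kato} and the absolute convergence of the sum in \eqref{trunc}. A bounded pointwise limit of martingales is a martingale, so we may let $n'\to\infty$.

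Now add \eqref{trunc}. The cubic terms cancel, except for those carrying the factor $e^{-\delta\lambda}$. We obtain the statement with $\|P_nw\|_s^2$ in place of $\|w\|_s^2$ and all sums restricted to $|m|\le n$. By \eqref{C1} and \eqref{C2}, every term is bounded uniformly in $n$ and converges as $n\to\infty$. Finally, $M$ is continuous because $E$ is.
\end{proof}

When $u'=0$, the formulas reduce to
\begin{equation}\label{ED}
E=\|u\|_s^2-2\CC(u,u,u),\qquad
\tfrac12D=\CC(F,u,u)+\CC(u,F,u)+\CC(u,u,F)-\RR(u,u,u).
\end{equation}

\subsection{The probability of blow-up}

Take $\delta=\infty$ in \eqref{ED}, so that $\RR=0$. Let $K^2=\kappa/(1+T)$, and stop when $\|u\|_s\ge K$. On $\{\|u_0\|_s<K\}$ and up to that time, \eqref{C2} and \eqref{kato} give
\[
\big|E-\|u\|_s^2\big|\le C_0\kappa^{-1/2}\|u\|_s^2,\qquad |D|\le\frac{C_0}{1+T}\|u\|_s^2 .
\]
If $\kappa\ge4C_0^2$, Lemma \ref{L:super} yields
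\[
\p\{\tau^*\le T\,|\,\F_0\}\le3e^{2C_0}K^{-2}\|u_0\|_s^2 .
\]
This bound is trivial on $\{\|u_0\|_s\ge K\}$. Taking expectations proves (2) and completes the proof of Theorem \ref{T:loc}. \qed

\section{Proof of Theorem \ref{T:phase}}\label{S4}

By restricting to events in $\F_0$, we may assume $\|u_0\|_s\le R$. Fix $T>0$ and put $T^*=T\wedge\tau^*$. Constants may depend on $\nu,\alpha,s,R,T$. We set
\[
\gamma=\min\Big\{\alpha-1,\frac{d-1}2\Big\},\qquad p=\frac d\gamma\in(2,\infty],\qquad
\|f\|_*=\begin{cases}\|f\|_{L^p}&\text{if }\alpha>1,\\ \|f\|_X&\text{if }\alpha=1.\end{cases}
\]
The case $\alpha=1$ occurs only for $d=2$. The hypothesis on $\alpha$ gives $d/2-\alpha\le\gamma$. Hence, for $\alpha>1$, we have $p<\infty$ and $H^\alpha\subset L^p$, and $\TT$ is bounded on $L^p$. In all cases,
\begin{equation}\label{sob}
\|f\|_{-\gamma}\lesssim\|f\|_{L^r},\qquad 1/r=1/2+1/p .
\end{equation}

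Extend $u$ by zero after $\tau^*$, so that $\|u(t)\|_0\le R$ for all $t$. Define
\[
\hat Z_k(t)=i\int_0^te^{-a_k(t-t')}\hat u_k(t')\dd\Theta_k(t'),\qquad v=u-Z .
\]
With $F=B(u,u)$, it follows from \eqref{ito} that
\begin{equation}\label{veq}
v_t+\tfrac{\nu^2}2\Lambda^{2\alpha}v=-F,\qquad v(0)=u_0,\qquad\text{on }[0,\tau^*).
\end{equation}
Since $F$ is continuous in $H^{s-1}$, both $v$ and $Z$ are continuous in $H^s$ on $[0,\tau^*)$. Moreover $v\in L^2_{\rm loc}([0,\tau^*);H^\alpha)$.

\subsection{Estimates on the stochastic convolution}

\begin{Lemma}\label{L:Z}
Almost surely, the following statements hold.
\begin{enumerate}
\item $\int_0^{T^*}\|Z\|_{L^q}^q\dd t<\infty$ for every $q<\infty$.
\item $\sup_{t<T^*}\sup_{0<\rho\le1}\rho^{1/4}\|S_\rho Z(t)\|_X<\infty$.
\item There is $\Xi\in L^2(0,T)$ such that $\|P_{2^n}Z(t)\|_X\le\sqrt n\,\Xi(t)$ for all $n\ge1$ and almost all $t\le T$.
\end{enumerate}
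\end{Lemma}

\begin{proof}
Fix $x$, a time $t^*$ and a bounded real multiplier $\mathfrak m(D)$. Each component of $\big(\mathfrak m(D)P_nS_{t^*-t}Z(t)\big)(x)$ is a martingale in $t\le t^*$. The Brownian motion $W_j$ drives only the modes $\pm j$. Therefore the quadratic variation is at most
\begin{equation}\label{qv}
C\sum_ka_k\int_0^te^{-2a_k(t^*-t')}|\hat u_k(t')|^2\dd t',
\end{equation}
uniformly in $x$ and $n$. Let $\V(t)$ denote the sum in \eqref{qv} when $t^*=t$.

Let $h\ge0$ be supported in $[0,T]$, and let $\mathcal Mh$ be its Hardy--Littlewood maximal function. Since $\int_{t'}^\infty a_ke^{-2a_k(t-t')}h(t)\dd t\le C\mathcal Mh(t')$ for every $k$, we have
\[
\int_0^T\V h\dd t\le CR^2\int_0^T\mathcal Mh\dd t .
\]
The maximal theorem and duality give the deterministic bound
\begin{equation}\label{V}
\|\V\|_{L^q(0,T)}\le C_q,\qquad 1<q<\infty .
\end{equation}

\textit{Proof of (1).} For $q>2$, the Burkholder--Davis--Gundy (BDG) inequality gives $\E|P_nZ(t,x)|^q\lesssim\E\V(t)^{q/2}$. Integrate in $t$ and $x$, use \eqref{V}, and let $n\to\infty$ by Fatou's lemma.

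\textit{Proof of (2).} Let $n\ge1$ and $t_j=j2^{-n}\le T$. Consider $M^{n,j}_t=S_{t_{j+2}-t}Z(t)$ for $t\le t_{j+1}$. Since $a_ke^{-2a_kr}\le1/r$, the quantity \eqref{qv} is at most
\[
CR^2\int_{2^{-n}}^{T+2}\frac{{\rm d}r}r\le Cn .
\]
By the BDG inequality at each $x$, we get $\E\sup_t\|M^{n,j}_t\|_{L^q}^q\le C_qn^{q/2}$. There are $O(2^n)$ values of $j$, so
\[
\E\sum_n2^{-2n}\sum_j\sup_t\|M_t^{n,j}\|_{L^q}^q<\infty .
\]
Hence $\sup_{j,t}\|M^{n,j}_t\|_{L^q}\le C(\omega)2^{2n/q}$.

Given $\rho\le1$ and $t<T^*$, choose $n$ and $j$ with $4\le2^n\rho<8$ and $t\in[t_j,t_{j+1}]$. Then $S_\rho Z(t)=S_{\rho'}M^{n,j}_t$ for some $\rho'\ge\rho/2$. By \eqref{smooth},
\[
\|S_\rho Z(t)\|_X\le C(\omega)\rho^{-\frac d{2\alpha q}-\frac2q}.
\]
It remains to take $q$ large.

\textit{Proof of (3).} By Bernstein's inequality, there is a grid of $O(2^{dn})$ points on which every real trigonometric polynomial of degree at most $2^n$ attains half of its sup norm. Let $\zeta$ be a component of $\pm P_{2^n}Z(t)$ or $\pm\TT P_{2^n}Z(t)$, evaluated at a grid point. By \eqref{qv}, the exponential supermartingale gives
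\[
\E\exp\big(\sqrt n\,\zeta-C_1n\V(t)\big)\le1
\]
for a suitable constant $C_1$. Define
\[
Y(t)=\sum_{n\ge1}2^{-(d+1)n}\sum_\zeta\exp\big(\sqrt n\,\zeta-C_1n\V(t)\big).
\]
Then $\E Y(t)\le C$, and every $\zeta$ at level $n$ satisfies
\[
\zeta\le C\sqrt n\,\big(1+\V(t)+\log^+Y(t)\big).
\]
Take $\Xi=C(1+\V+\log^+Y)$. It is square integrable by \eqref{V} and the bound $(\log^+Y)^2\lesssim Y$.
\end{proof}

\subsection{A priori bounds of Prodi--Serrin type}

For $0<\delta\le1$, put
\[
K_\delta(f)=\sup_{0<\rho\le\delta}\rho^{1-\frac1{2\alpha}}\|S_\rho f\|_X .
\]
This is a continuous norm on $H^s$.

\begin{Proposition}\label{P:serrin}
Almost surely, there is $g\in L^1(0,T^*)$ such that
\begin{equation}\label{serrin}
\|u(t)\|_*^2\le g(t)\log\big(e+\|u(t)\|_s\big)\qquad\text{for almost all }t<T^*.
\end{equation}
Moreover, almost surely,
\begin{equation}\label{small}
\lim_{\delta\to0}\ \sup_{t<T^*}K_\delta(u(t))=0 .
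\end{equation}
\end{Proposition}

\begin{proof}
\textit{Step 1: Dissipation of $v$.} Test \eqref{veq} with $v$. Since $\TT u$ is divergence free and $u=v+Z$,
\[
\frac12\frac{\rm d}{{\rm d}t}\|v\|_0^2+\frac{\nu^2}2\|v\|_\alpha^2
=\int(\TT u\cdot\nabla v)\cdot u=\int(\TT u\cdot\nabla v)\cdot Z .
\]
With $\vartheta=d/(4\alpha)<1$ we have $\|v\|_{L^4}\lesssim\|v\|_0^{1-\vartheta}\|v\|_\alpha^\vartheta$. The right-hand side is therefore at most
\[
C\big(\|v\|_{L^4}+\|Z\|_{L^4}\big)\|v\|_\alpha\|Z\|_{L^4}
\le\frac{\nu^2}4\|v\|_\alpha^2+C\|Z\|_{L^4}^{\frac2{1-\vartheta}}\|v\|_0^2+C\|Z\|_{L^4}^4 .
\]
Lemma \ref{L:Z}(1) and Gr\"onwall's inequality give, almost surely,
\begin{equation}\label{diss}
\sup_{t<T^*}\|v\|_0^2+\int_0^{T^*}\|v\|_\alpha^2\dd t<\infty .
\end{equation}

\textit{Step 2: Proof of \eqref{serrin}.} If $\alpha>1$, take $g=C\|v\|_\alpha^2+C\|Z\|_{L^p}^2$. If $\alpha=1$, then $d=2$ and $s>2$. For every $n\ge1$, the Cauchy--Schwarz inequality and Lemma \ref{L:Z}(3) give
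\[
\|u\|_X\le\|P_{2^n}v\|_X+\|P_{2^n}Z\|_X+\|(1-P_{2^n})u\|_X
\lesssim\sqrt n\,\big(\|v\|_1+\Xi\big)+2^{-n}\|u\|_s .
\]
Choose $n=\lceil\log_2(2+\|u\|_s)\rceil$ and take $g=C(1+\|v\|_1^2+\Xi^2)$.

\textit{Step 3: Proof of \eqref{small}.} We first claim that
\[
\int_0^{T^*}\|F\|_{-\alpha}^2\dd t<\infty .
\]
If $\alpha>1$, then \eqref{sob} gives $\|F\|_{-\alpha}\le\|F\|_{-1-\gamma}\lesssim\|u\|_0\|u\|_{L^p}$. If $\alpha=1$, then $\|F\|_{-1}\lesssim\|u\|_{L^4}^2\lesssim\|v\|_0\|v\|_1+\|Z\|_{L^4}^2$. In both cases the claim follows from \eqref{diss} and Lemma \ref{L:Z}(1).

Let $v_k^*=\sup_{t<T^*}|\hat v_k(t)|$. Duhamel's formula for \eqref{veq} gives
\[
v_k^*\le|\hat u_k(0)|+(2a_k)^{-1/2}\|\hat F_k\|_{L^2(0,T^*)},
\]
so $\sum_k(v_k^*)^2<\infty$. For $\rho\le1$, $t<T^*$ and any $n$,
\[
\rho^{1-\frac1{2\alpha}}\|S_\rho v(t)\|_X\lesssim\rho^{\frac12}\sum_{|k|\le n}v_k^*
+\rho^{1-\frac{d+2}{4\alpha}}\Big(\sum_{|k|>n}(v_k^*)^2\Big)^{1/2}.
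\]
The last power of $\rho$ is non-negative by the hypothesis on $\alpha$. Choosing first $n$ large and then $\delta$ small, we obtain \eqref{small} for $v$. For $Z$ it follows from Lemma \ref{L:Z}(2), because $1-\frac1{2\alpha}\ge\frac12$.
\end{proof}

\subsection{Estimates on the corrector}

\begin{Lemma}\label{L:phase}
There is $C_2$ such that, for $0<\delta\le1$, the quantities in \eqref{ED} satisfy
\[
\big|E-\|u\|_s^2\big|\le C_2K_\delta(u)\|u\|_s^2,\qquad |D|\le C_\delta\big(1+\|u\|_*^2\big)\|u\|_s^2 .
\]
\end{Lemma}

\begin{proof}
If two vectors of a triad coincide, then all three are parallel, and $\tr_{klm}=0$ by Assumption \ref{A2}. For all other triads, $\lambda_{klm}=a_k+a_l+a_m$. Hence
\[
\CC(f,g,h)=\int_0^\delta\langle B(S_\rho f,S_\rho g),S_\rho h\rangle_s\dd\rho,\qquad
\RR(f,g,h)=\langle B(S_\delta f,S_\delta g),S_\delta h\rangle_s .
\]
Write $s'=s+\frac12$. The divergence form of $B$ and \eqref{leib} with $p=\infty$ give
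\begin{equation}\label{tri}
|\langle B(f,g),h\rangle_s|\lesssim\big(\|f\|_X\|g\|_{s'}+\|f\|_{s'}\|g\|_X\big)\|h\|_{s'}.
\end{equation}
We use \eqref{square} with $\beta=\frac12$ and with $\beta=\alpha+\frac12$:
\begin{equation}\label{two}
\int_0^\infty\rho^{\frac1{2\alpha}-1}\|S_\rho u\|_{s'}^2\dd\rho\lesssim\|u\|_s^2,\qquad
\int_0^\infty\rho^{\frac1{2\alpha}}\|S_\rho F\|_{s'}^2\dd\rho\lesssim\|F\|_{s-\alpha}^2 .
\end{equation}
By \eqref{tri} and the first of these bounds, $|\CC(u,u,u)|\lesssim K_\delta(u)\|u\|_s^2$. Also, \eqref{tri} and \eqref{smooth} give $|\RR(u,u,u)|\le C_\delta\|u\|_0\|u\|_s^2$.

By \eqref{tri}, the three remaining terms of $D$ are bounded by a constant times
\begin{equation}\label{quartic}
\int_0^\delta\|S_\rho F\|_X\|S_\rho u\|_{s'}^2\dd\rho+\int_0^\delta\|S_\rho u\|_X\|S_\rho F\|_{s'}\|S_\rho u\|_{s'}\dd\rho .
\end{equation}
Recall that $F=\Pi\operatorname{div}(\TT u\otimes u)$ and $\gamma\le\alpha-1$. For $\rho\le1$, we have
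\begin{align*}
\|S_\rho F\|_X&\lesssim\rho^{-\frac{1+2\gamma}{2\alpha}}\|\TT u\otimes u\|_{L^{p/2}}\lesssim\rho^{\frac1{2\alpha}-1}\|u\|_*^2,\\
\|S_\rho u\|_X&\lesssim\rho^{-\frac\gamma{2\alpha}}\|u\|_*\le\rho^{\frac1{2\alpha}-\frac12}\|u\|_*,\\
\|F\|_{s-\alpha}&\le\|F\|_{s-1-\gamma}\lesssim\|u\|_*\|u\|_s .
\end{align*}
The first two lines follow from \eqref{smooth}, except for the second when $\alpha=1$. In that case we use that the heat semigroup is a contraction on $L^\infty$. The third line follows from \eqref{sob} and \eqref{leib}.

The first integral in \eqref{quartic} is now at most $C\|u\|_*^2\|u\|_s^2$, by \eqref{two}. The weight $\rho^{\frac1{2\alpha}-\frac12}$ is the geometric mean of the two weights in \eqref{two}. So the Cauchy--Schwarz inequality bounds the second integral by
\[
C\|u\|_*\|F\|_{s-\alpha}\|u\|_s\lesssim\|u\|_*^2\|u\|_s^2 .\qedhere
\]
\end{proof}

\subsection{End of the proof}

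For $\delta\in\{1,\frac12,\frac13,\dots\}$, define the stopping time
\[
\tau_\delta=\inf\big\{t<\tau^*:\ C_2K_\delta(u(t))\ge\tfrac12\big\}.
\]
By \eqref{small}, the event $\{\tau^*\le T\}$ is contained, up to a null set, in the union of the events
\[
A_\delta=\{\tau^*\le T,\ \tau_\delta=\infty\}.
\]
We show that each $A_\delta$ is null.

Before $\tau_\delta$ we have $\frac12\|u\|_s^2\le E\le\frac32\|u\|_s^2$. The function $\Psi(y)=\log\log(e+y)$ is non-negative, increasing and concave on $[0,\infty)$. By Lemma \ref{L:phase} and \eqref{serrin}, we have $\Psi'(E)D\le C_\delta(1+g)$. Lemma \ref{L:corr} and It\^o's formula give, for $t<T^*\wedge\tau_\delta$,
\begin{equation}\label{final}
0\le\Psi(E(t))\le\Psi(E(0))+C_\delta\int_0^{T^*}(1+g)\dd t'+\widetilde M_t,\qquad
\widetilde M_t=\int_0^{t\wedge T\wedge\tau_\delta}\Psi'(E)\dd M .
\end{equation}
Thus almost every path of the continuous local martingale $\widetilde M$ is bounded below on $[0,\tau^*)$.

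When $\widetilde M$ is stopped on first reaching $-n$, the process $n+\widetilde M$ is a non-negative local martingale, and so it is bounded almost surely. Letting $n\to\infty$, we see that almost every path of $\widetilde M$ is also bounded above.

By \eqref{final}, $\|u\|_s$ is bounded on $[0,\tau^*)$ for almost every $\omega\in A_\delta$. This contradicts the definition of $\tau^*$ unless $\p(A_\delta)=0$. Since $T$ is arbitrary, $\tau^*=\infty$ almost surely. For smooth data, apply this result for every integer $s>d/2+1$ and use uniqueness. \qed

\section{Proof of Theorem \ref{T:local}}\label{S5}

\subsection{Trilinear estimates}

In this section $s\ge0$, and constants may depend on $\nu$. Put $[F]_\sigma=\sup_{m\ne0}|m|^{\sigma-1}|\hat F_m|$. The divergence form of $B$ and the Cauchy--Schwarz inequality give, for $\sigma\ge0$,
\begin{equation}\label{Fb}
[B(f,g)]_\sigma\lesssim\|f\|_0\|g\|_\sigma+\|f\|_\sigma\|g\|_0 .
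\end{equation}
Since $d\le3$, the series $\sum_{k\neq0}|k|^{-4}$ converges. Hence
\begin{equation}\label{sums}
\sum_k|k|^{-2}|\hat f_k|\lesssim\|f\|_0,\qquad\sum_k|k|^{-5}|\hat F_k|\lesssim[F]_0,\qquad\|F\|_{s-3}\lesssim[F]_s .
\end{equation}
By \eqref{nonres}, we have $N^{2s+1}\lambda_{klm}^{-1/2}\lesssim N^{2s}\ell^{-2}$. Using \eqref{elem} and arguing as in Lemma \ref{L:conv}, we find
\begin{equation}\label{C3}
\delta^{-1/2}|\CC(f,g,h)|+\delta^{1/2}|\RR(f,g,h)|
\lesssim\|f\|_0\|g\|_s\|h\|_s+\|f\|_s\|g\|_0\|h\|_s+\|f\|_s\|g\|_s\|h\|_0 .
\end{equation}
We also have $N^{2s+1}\lambda_{klm}^{-1}\lesssim N^{2s-3}\ell^{-2}$. This gives, with $F$ in any of the three positions,
\begin{equation}\label{C4}
|\CC(F,g,h)|\lesssim[F]_0\|g\|_s\|h\|_s+[F]_s\big(\|g\|_0\|h\|_s+\|g\|_s\|h\|_0\big).
\end{equation}
Indeed, if $F$ carries the smallest frequency, we bound the weight by $N^{2s}\ell^{-5}$ and use the second estimate in \eqref{sums}. Otherwise we place the factor $N^{s-3}$ on $F$ and use the first and third estimates. Both \eqref{C3} and \eqref{C4} hold with absolute values inside the sums.

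\subsection{Global regularity}

Let $s>d/2+1$. We may assume $\|u_0\|_0\le R$, so that $\|u(t)\|_0\le R$ on $[0,\tau^*)$. By \eqref{Fb}, \eqref{C3} and \eqref{C4}, we can choose $\delta=\delta(s,\nu,R)$ so that the quantities in \eqref{ED} satisfy
\[
\tfrac12\|u\|_s^2\le E\le\tfrac32\|u\|_s^2,\qquad|D|\le CE .
\]
Apply Lemma \ref{L:super} up to the first time at which $\|u\|_s\ge n$. Conditionally on $\F_0$, the probability that this time is at most $T$ does not exceed $3e^{CT}\|u_0\|_s^2/n^2$. Letting $n\to\infty$ gives $\tau^*=\infty$. The moment bound follows from the first assertion of Lemma \ref{L:super} and Fatou's lemma.

\subsection{Weak solutions}

Now take $s=0$, and let $u,u'$ be weak solutions with $\|u_0\|_0,\|u_0'\|_0\le R$. Put
\[
\tau=\inf\{t:\|u(t)\|_0+\|u'(t)\|_0>2R\}.
\]
Weak solutions are weakly continuous in $H^0$. Hence $\tau$ is a stopping time, and $\|u\|_0+\|u'\|_0\le2R$ on the closed interval $[0,\tau]$.

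By Assumption \ref{A2}, we have $\widehat{\TT f}_k\cdot l=-\widehat{\TT f}_k\cdot m$. So the sum in \eqref{trunc} converges absolutely for functions in $H^0$. The proof of Lemma \ref{L:corr} therefore applies with $s=0$, using \eqref{Fb}, \eqref{C3} and \eqref{C4} in place of \eqref{kato}, \eqref{C1} and \eqref{C2}. It shows that $M_{t\wedge\tau}$ is a martingale, which is continuous if $u$ and $u'$ are continuous in $H^0$.

By \eqref{Fb}, we have $[F]_0+[F']_0\lesssim R^2$ and $[G]_0\lesssim R\|w\|_0$. For small $\delta$ we obtain, on $[0,\tau]$,
\begin{equation}\label{L2}
\tfrac12\|w\|_0^2\le E\le\tfrac32\|w\|_0^2,\qquad|D|\le CE .
\end{equation}
If $u_0=u_0'$, taking expectations and applying Gr\"onwall's inequality gives $w(t\wedge\tau)=0$ almost surely for each $t$. By weak continuity, $w=0$ on $[0,\tau]$. We have $\tau\to\infty$ as $R\to\infty$, and general data are handled by restricting to $\{\|u_0\|_0\le R\}\in\F_0$. This proves uniqueness.

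For existence, assume again $\|u_0\|_0\le R$. Let $u^{(n)}$ be the global solution with datum $P_nu_0$. These solutions conserve energy, so $\tau=\infty$ for any two of them. By \eqref{L2} and Lemma \ref{L:super},
\[
\E\sup_{t\le T}\|u^{(n)}-u^{(n')}\|_0\le C_T\,\E\|(P_n-P_{n'})u_0\|_0 .
\]
Hence $u^{(n)}$ converges in $L^1(\Omega;C([0,T];H^0))$ for every $T$. The limit is adapted and conserves energy. Passing to the limit in each Fourier coefficient of \eqref{path} shows that it is a weak solution. \qed

\section{Proof of Theorem \ref{T:lip}}\label{S6}

We use Lemma \ref{L:corr} on $[0,\tau]$, where $\|u\|_s,\|u'\|_s\le2R$. By \eqref{C1}, we can choose $\delta=\delta(s,\kappa,R)$ so that
\[
\tfrac12\|w\|_s^2\le E\le\tfrac32\|w\|_s^2 .
\]
By \eqref{kato},
\[
\|F\|_{s-1}+\|F'\|_{s-1}\lesssim R^2,\qquad\|G\|_{s-1}\lesssim R\|w\|_s .
\]
Apply \eqref{C2} to each of the six terms of $D$ involving $\CC$, placing the $H^{s-1}$ norm on $F$, $F'$ or $G$. Apply \eqref{C1} to the two terms involving $\RR$. This gives
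\[
|D|\lesssim\big(\kappa^{-1}R^2+(\delta\kappa)^{-1/2}R\big)\|w\|_s^2\le CE .
\]
The last inequality of Lemma \ref{L:super} now yields
\[
\E\sup_{t\le T\wedge\tau}\|w(t)\|_s\le2\sqrt3\,e^{CT/2}\,\E\|w(0)\|_s .
\]
The bound on the Galerkin approximations in Section \ref{S3} gives the deterministic lower bound $\tau\ge1/(2C_1R)$. This proves the final assertion. \qed

\end{document}
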